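\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\W}{\mathrm W}
\newcommand{\Ainf}{\mathrm A_{\mathrm{inf}}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tx}{\tilde\xi}
\newcommand{\RG}{R\Gamma}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Cart}{Cart}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\Spec}{Spec}

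\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{motivation}[theorem]{Motivation}
\newtheorem{notation}[theorem]{Notation}

\title[De Rham-Witt cohomology over a general base]{De Rham-Witt cohomology over a general base\\ and the Langer-Zink conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the structure theory of de Rham-Witt cohomology from perfect fields to arbitrary $p$-adic base rings. First, we show that the Nygaard functor embeds $V$-complete Cartier complexes fully faithfully into predisplays, over the Witt vectors of any ring and over $\Ainf$ of a perfectoid ring. The inverse is the limit of the iterated Nygaard filtrations. Next, we show that the de Rham-Witt cohomology of any smooth proper family corresponds to a perfect complex of displays, which satisfies base change, the K\"unneth formula, and Poincar\'e duality. We deduce the display conjecture of Langer and Zink in all degrees and at all primes, without liftability hypotheses, and a Hodge-Witt decomposition for every family with ordinary fibres.
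\end{abstract}

\maketitle
\tableofcontents

\begin{flushright}
\emph{``Mathematics is the art of giving the same name to different things.''}

Henri Poincar\'e
\end{flushright}

\section{Introduction}

The de Rham-Witt complex of Langer and Zink \cite{LZ04} makes sense over a general base, but the structure theorems for its cohomology have been available mainly over perfect fields. This paper proves such theorems over every $p$-adically complete ring. Our route is through the \emph{Nygaard complexes}
\begin{equation}\label{eq:nygaard}
\cN^i\W\Omega=\Big(\W\Omega^0\xra d\dotsb\xra d\W\Omega^{i-1}\xra{dV}\W\Omega^i\xra d\W\Omega^{i+1}\xra d\dotsb\Big).
\end{equation}
These, and their prismatic analogues, are already central in two situations.

\begin{example}
Let $X$ be smooth and proper over a perfect field $k$. The groups $H^q(X,\W\Omega^j)$ need not be finitely generated over $\W(k)$, but Illusie-Raynaud \cite{IR83} showed that they are coherent over the ring generated by $F$, $V$, and $d$. Ekedahl proved duality and K\"unneth theorems for them \cite{Eke84}. He also showed that \eqref{eq:nygaard} gives an equivalence between bounded coherent complexes over this ring and bounded coherent complexes of $F$-gauges \cite{Eke86}.
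\end{example}

\begin{example}\label{ex:intro-tr}
Let $S$ be $p$-completely smooth over a perfectoid ring $R$. Sulyma \cite{Sul26} computes the $\mathrm{RO}(G)$-graded $\TR$ of $S$, in a large range of degrees, in terms of the groups $\W_n\Omega^j_{S/R}$. The input is the Nygaard filtration on prismatic cohomology, glued to itself along Frobenius. The same gluing produces Andriopoulos' \emph{iterated Nygaard filtrations} \cite{And24}, which describe the spectra
\[ \TC^-\times_{\TP}\dotsb\times_{\TP}\TC^-. \]
Sulyma proposes these as the way to understand the passage from cyclotomic spectra to Cartier modules, and raises the problem of understanding their limit $\TR^{h\mathbf T}$ \cite[\S3.3]{Sul26}.
\end{example}

We will show that Nygaard complexes and de Rham-Witt forms carry the same information over any base, and that the Nygaard side is always finite. Here are two reasons to want this.

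\begin{motivation}[Displays]\label{mot:lz}
Let $p$ be nilpotent in $R$, and let $X$ be smooth and proper over $R$. Suppose that $X$ has a compatible system of smooth lifts over the rings $\W_n(R)$, each with finite locally free Hodge cohomology and degenerate Hodge-de Rham spectral sequence. Langer and Zink conjectured that for each $m$ the modules $H^m(X,\cN^i\W\Omega_{X/R})$ form a \emph{display} \cite[Conjecture 5.8]{LZ07}. This is a form of Mazur's theorem on Frobenius and the Hodge filtration which remains meaningful over non-reduced bases. It was known for $m<p$ and $X$ projective, when $R$ is reduced \cite[Theorem 5.7]{LZ07} or local \cite[Theorem 1.1]{GL21}.
\end{motivation}

\begin{motivation}[Families]
Computations such as those of Example \ref{ex:intro-tr} are local. To use them on a proper scheme $X$, one needs to know what finite amount of data controls the cohomology of all the sheaves $\W_n\Omega^j_{X/R}$, and how this data changes with $R$.
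\end{motivation}

\begin{warning}
One cannot work with a single $j$ at a time. For an elliptic curve over a perfect field, the Euler characteristic of $\RG(\W\cO)$ is $0$ in the ordinary case and $-1$ in the supersingular case. So in a family, these complexes need not be the fibres of a perfect complex.
\end{warning}

\subsection{Cartier complexes and displays}

A \emph{Cartier ring} is a ring $A$ with operators $F$ and $V$ such that $FV$ is multiplication by an element $\tx$. The main examples are $\W(R)$ for any ring $R$, and $\Ainf(R)$ for $R$ perfectoid. A \emph{Cartier complex} is a complex of $A$-modules in degrees $\ge0$ with operators $F,V$ obeying the de Rham-Witt relations. Its Nygaard complexes form a \emph{predisplay}, that is, a complex of graded modules over a certain graded ring $\cS$, together with divided Frobenii. A \emph{perfect display} is a predisplay which is perfect over $\cS$ and whose linearized Frobenius is invertible. See \S\ref{sec:notation} for the definitions.

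\begin{theorem}[Theorem \ref{thm:equivalence}, Proposition \ref{prop:iterated}]\label{thm:A}
For any Cartier ring $A$, the Nygaard functor
\[ \cN\colon D(\Cart(A))\longrightarrow\Pre(A) \]
is fully faithful on $V$-complete objects. Such an object $M$ satisfies
\[ M^{\ge i}\simeq\lim\big(\cN^iM\times_{\cN^0M}\dotsb\times_{\cN^0M}\cN^iM\big). \]
If $A$ is $\tx$-complete, every perfect display comes from a $V$-complete object. If $A=\W(R)$, then $\cN$ restricts to an equivalence between $(p,V)$-complete objects and $(p,t)$-complete predisplays.
\end{theorem}

\begin{remark}
Over a perfect field this is a form of Ekedahl's equivalence, which Zhang \cite{Zha26} has recently reproved and made symmetric monoidal. Zhang also identifies the limit of the iterated Nygaard filtrations in that case. An absolute version over $\Z_p$, with an $\mathbf E_1$-algebra in place of the ring generated by $F,V,d$, appears in \cite{Abs26}. The topological counterparts are due to Antieau-Nikolaus \cite{AN21} and Antieau-Riggenbach \cite{AR24}. We follow Ekedahl's strategy of computing a left adjoint on generators (see \cite{Yan26} for an account). A grading on the free Cartier complex lets us do this with no hypothesis on $F$.
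\end{remark}

\subsection{Smooth proper families}

Let $R$ be a $p$-adically complete ring, for instance one in which $p$ is nilpotent. Let $X$ be a smooth proper $p$-adic formal scheme over $R$ of relative dimension $d$, and put
\[ M_X=\RG(X,\W\Omega^*_{X/R})\in D(\Cart(\W(R))),\qquad \cP(X/R)=\cN M_X. \]
Write $\cS(R)$ for the graded ring attached to $\W(R)$.

\begin{theorem}[\S\ref{sub:finite}, \S\ref{sub:duality}]\label{thm:B}
The object $M_X$ is $V$-complete, and $\cP(X/R)$ is a perfect display. It has the following properties.
\begin{enumerate}
\item Its base change along $\cS(R)\to R[t]$ is the Hodge-filtered de Rham cohomology of $X$.
\item For every map $R\to R'$ of $p$-adically complete rings, $\cP(X/R)\otimes_{\cS(R)}\cS(R')\simeq\cP(X_{R'}/R')$.
\item If $X'$ is also smooth and proper over $R$, then $\cP(X/R)\otimes\cP(X'/R)\simeq\cP(X\times X'/R)$.
\item The diagonal defines a map of perfect displays $\cS(R)(-d)[-2d]\to\cP(X/R)\otimes\cP(X/R)$, which induces $\cP(X/R)^\vee(-d)[-2d]\simeq\cP(X/R)$.
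\end{enumerate}
\end{theorem}

By Theorem \ref{thm:A}, the perfect complex $\cP(X/R)$ determines $M_X$ with all of its operators, and conversely. In particular, the Hodge-Witt cohomology of a base change or of a product is determined functorially by that of the factors.

\subsection{The conjectures of Langer and Zink}

Write $H^m_{\mathrm{crys}}(X/\W_n(R))=H^m(X,\W_n\Omega^\bullet_{X/R})$. When $p$ is nilpotent in $R$, this is crystalline cohomology by \cite[Theorem 3.5]{LZ04}.

\begin{theorem}[\S\ref{sub:lz}]\label{thm:C}
The following are equivalent.
\begin{enumerate}
\item[(i)] All $H^q(X,\Omega^j_{X/R})$ are projective over $R$, the Hodge-de Rham spectral sequence of $X/R$ degenerates, and all $H^m_{\mathrm{crys}}(X/\W_n(R))$ are projective over $\W_n(R)$.
\item[(ii)] For every $m$, the modules $H^m(X,\cN^i\W\Omega_{X/R})$ form a display.
\end{enumerate}
In particular, \cite[Conjecture 5.8]{LZ07} is true.
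\end{theorem}

The proof in \cite{GL21} goes through a second conjecture of Langer and Zink, which compares $\cN^i$ with the Hodge filtration of a lift. Langer proved it for $i<p$ \cite{Lan18}. It is false in general, because of an example of Petrov (Remark \ref{rmk:false}). We use lifts only on small affine opens, and we never glue them. The passage to proper $X$ is made by a Nakayama lemma over $\cS(R)$.

\begin{theorem}[\S\ref{sub:ordinary}]\label{thm:D}
Suppose that the geometric fibres of $X$ over $\Spec R/p$ are ordinary. Then each $\RG(X,\W\Omega^j_{X/R})$ is a perfect $\W(R)$-complex, its formation commutes with base change, and the linearization of $F$ on it is an equivalence. The slope spectral sequence degenerates at $E_1$, and there is a canonical decomposition of perfect displays
\[ \cP(X/R)\simeq\bigoplus_j\cS(R)(-j)\otimes_{\W(R)}\RG(X,\W\Omega^j_{X/R})[-j]. \]
\end{theorem}

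Over a perfect field the decomposition is due to Illusie-Raynaud \cite[IV.4]{IR83}. Gregory-Langer \cite{GL22} obtained it over Artinian local rings when $d<p$, under hypotheses of liftability, freeness, and degeneration.

\begin{remark}
Prismatic $F$-gauges \cite{Bha22} also give rise to displays \cite{GM24}. We expect that the one attached to $X$ gives $\cP(X/R)$, but we neither prove nor use this. We also do not treat the relative displays of \cite[Theorem 1.2]{GL21}, and we describe tensor products only on the display side.
\end{remark}

\subsection{Overview}

We set up notation in \S\ref{sec:notation}. We prove the equivalence in \S\ref{sec:equivalence}, and return to $\TR^{h\mathbf T}$ at the end of that section. We study Nygaard complexes of smooth schemes in \S\ref{sec:geometry}, which uses only Definition \ref{def:complete} from \S\ref{sec:equivalence}. The applications are in \S\ref{sec:applications}.

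\section{Notation}\label{sec:notation}

Fix a prime $p$. Rings are commutative. Derived categories are stable $\infty$-categories with cohomological indexing. Tensor products, limits, and quotients $M/f$ of complexes are derived. A complex is \emph{$f$-complete} if the limit of the tower $\dotsb\xra fM\xra fM$ vanishes. Graded modules have \emph{weights}, written as subscripts, and $P(-j)_i=P_{i-j}$. The Witt vectors $\W_n$ have length $n$, which differs by one from the indexing of \cite{Sul26}.

\begin{notation}[Cartier rings]
A \emph{Cartier ring} is a ring $A$ with a ring endomorphism $F$, an additive endomorphism $V$, and an element $\tx$, such that $V(F(a)b)=aV(b)$ and $FV(a)=\tx a$. Put $\tx_n=\tx F(\tx)\dotsm F^{n-1}(\tx)$. For $A=\W(R)$ we have $\tx=p$. For $A=\Ainf(R)$ with $R$ perfectoid, we choose a generator $\xi$ of the kernel of $A\to R$, and take $F=\phi$, $V=\xi\phi^{-1}$, $\tx=\phi(\xi)$.
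\end{notation}

\begin{notation}[Cartier complexes]
A \emph{Cartier module} is an $A$-module $E$ with additive maps $F,V$ such that
\[ F(am)=F(a)Fm,\qquad V(F(a)m)=aVm,\qquad V(aFm)=V(a)m,\qquad FVm=\tx m. \]
A \emph{Cartier complex} is a complex of $A$-modules $M^0\xra dM^1\xra d\dotsb$ whose terms are Cartier modules, and in which $FdV=d$. Since $VF=V(1)$ commutes with $d$, we get
\begin{equation}\label{eq:relations}
dF=FdVF=\tx Fd,\qquad Vd=VFdV=dV\tx.
\end{equation}
These form a Grothendieck abelian category $\Cart(A)$. An object $M\in D(\Cart(A))$ is represented by a double complex, with columns $M^j$. We write $M^{\ge i}$ and $M^{<i}$ both for its brutal truncations in the $j$ direction and for their totalizations. We always totalize using products.
\end{notation}

\begin{notation}[Frames]
For a Cartier module $E$, put
\[ \cS(E)=\bigoplus_{a\ge0}Et^a\ \oplus\ \bigoplus_{a\ge1}\ang E_a. \]
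Here $Et^a$ is a copy of $E$ in weight $-a$, and $\ang E_a$ is a copy of $E$ in weight $a$. For $b\in A$ and $m\in E$, set
\begin{gather*}
b\ang m_a=\ang{F(b)m}_a,\qquad \ang b_am=\ang{bFm}_a,\qquad \ang b_a\ang m_c=\ang{bm}_{a+c},\\
t\ang m_1=Vm,\qquad t\ang m_{a+1}=\ang{\tx m}_a.
\end{gather*}
The axioms say that $t$ is linear for these products. Hence $\cS=\cS(A)$ is a graded ring, and $\cS(E)$ is a graded $\cS$-module. For $A=\W(R)$ this is Lau's Witt frame \cite{Lau21}, which we abbreviate to $\cS(R)$. Put $u=\ang1_1$. For $A=\Ainf(R)$ we get $\cS=A[u,t]/(ut-\xi)$.

Define $\sigma\colon\cS(E)\to E$ by $\sigma(mt^a)=\tx^aFm$ and $\sigma\ang m_a=m$. On $\cS$ this is a ring map, which identifies $A$ with the weight $0$ part of $\cS[1/u]$. So for a complex $P$ of graded $\cS$-modules,
\begin{equation}\label{eq:sigma}
\sigma^*P:=P\otimes_{\cS,\sigma}A\simeq\colim(P_0\xra uP_1\xra u\dotsb).
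\end{equation}
\end{notation}

\begin{notation}[Predisplays]\label{not:pre}
A complex $P$ of graded $\cS$-modules is \emph{effective} if $t\colon P_{i+1}\to P_i$ is an equivalence for $i<0$. In that case $P_0=P[1/t]_0$. The effective complexes are generated under colimits and shifts by the $\cS(-r)$ with $r\ge0$.

A \emph{predisplay} is an effective $P$ with a map $\varphi\colon\sigma^*P\to P_0$ in $D(A)$. We also write $\varphi$ for the induced maps $P_i\to P_0$. Predisplays form a lax equalizer $\Pre(A)$ in the sense of \cite[Proposition II.1.5]{NS18}. It is presentable and stable, its limits and colimits are computed weightwise, and
\begin{equation}\label{eq:hom}
\RHom(P,P')=\fib\big(\RHom_\cS(P,P')\to\RHom_A(\sigma^*P,P'_0)\big),\qquad f\mapsto\varphi'\circ\sigma^*f-f_0\circ\varphi.
\end{equation}
Tensor products and base changes are formed on underlying complexes. We regard $\cS(-r)$ as a predisplay in which $\varphi$ multiplies the generator by $t^r$.

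A \emph{perfect display} is a predisplay with $P$ perfect over $\cS$ and $\varphi$ an equivalence. It is a \emph{display} if moreover $P=\bigoplus_{j\ge0}\cS(-j)\otimes_AL_j$ for finite projective $A$-modules $L_j$. Let $A=\W(R)$ and $I=V\W(R)$. Then this says that
\[ P_i=\bigoplus_{j<i}I\otimes L_j\ \oplus\ \bigoplus_{j\ge i}L_j, \]
and that the maps $\varphi|_{L_j}$ add up to an isomorphism $\bigoplus F^*L_j\to P_0$. These are the displays given by standard data in \cite{LZ07}. The structure maps there are $\iota_i=t$, $\alpha_i(V(a)\otimes x)=\ang a_1x$, and $F_i=\varphi$.
\end{notation}

\begin{notation}[The Nygaard functor]
For a Cartier complex $M$, let $\cN M$ be the complex with $\cS(M^j)(-j)$ in degree $j$ and differential
\[ \partial(mt^a)=dm\cdot t^{a+1},\qquad\partial\ang m_1=dVm,\qquad\partial\ang m_{a+1}=\ang{dm}_a. \]
Its weight $i$ part $\cN^iM$ is the complex \eqref{eq:nygaard} for $M$. In particular $\cN^0M=M$. Define $\varphi\colon\cN^iM\to\cN^0M$ by applying $\sigma$ in each degree. Explicitly,
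\[ (t\colon\cN^{i+1}\to\cN^i)=(\tx,\dotsc,\tx,V,1,1,\dotsc),\qquad(\varphi\colon\cN^i\to\cN^0)=(1,\dotsc,1,F,\tx F,\tx^2F,\dotsc), \]
with $V$ and $F$ in degree $i$. For $M=\W\Omega$ these are the maps of \cite{LZ07}; see \cite[\S1]{GL21}.
\end{notation}

\begin{lemma}\label{lem:leibniz}
The differential $\partial$ is $\cS$-linear, and $\varphi$ is a $\sigma$-semilinear chain map. Suppose $M$ is a commutative dg $A$-algebra on which $F$ is multiplicative and $V(Fm\cdot m')=mVm'$. Then $\cN M$ is a commutative dg $\cS$-algebra, and $\varphi$ is multiplicative.
\end{lemma}
\begin{proof}
The relations \eqref{eq:relations} and $FdV=d$ give $\partial^2=0$, $\partial t=t\partial$, and $d\varphi=\varphi\partial$. In the algebra case, products are defined by the same formulas as in $\cS$. Since $\partial$ commutes with $t$, it suffices to check the Leibniz rule on $mm'$, $m\ang{m'}_a$, and $\ang m_a\ang{m'}_c$. The first case is clear. The second reads
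\[ dV(Fm\cdot m')=dm\cdot Vm'\pm m\,dVm'\quad(a=1),\qquad d(Fm\cdot m')=\tx Fdm\cdot m'\pm Fm\,dm'\quad(a\ge2). \]
The third is the Leibniz rule for $d$, combined with $FdV=d$ when $a$ or $c$ is $1$. Linearity for general $M$ follows by applying this to the square-zero extension $A\oplus M$.
\end{proof}

Product totalization preserves columnwise quasi-isomorphisms, so we get a functor $\cN\colon D(\Cart(A))\to\Pre(A)$.

\begin{notation}[Truncations]
The formulas defining $\cS$ and $\cN$ do not need the source and target of $F$ to agree. Using $\W_{n+1}$ in the summands $Et^a$ and $\W_n$ in the summands $\ang E_a$, we get a quotient $\cS^{(n)}(R)$ of $\cS(R)$. For an $R$-algebra $S$ we likewise get a dg $\cS^{(n)}(R)$-algebra $\cN^{(n)}_{S/R}$, whose weight $i$ part is
\[ \W_n\Omega^0_{S/R}\to\dotsb\to\W_n\Omega^{i-1}_{S/R}\xra{dV}\W_{n+1}\Omega^i_{S/R}\to\dotsb. \]
For $n=0$ we have $\cS^{(0)}(R)=R[t]$, and $\cN^{(0)}_{S/R}$ is the Hodge-filtered de Rham complex. We regard $R$ as an $\cS(R)$-algebra by further setting $t=0$.
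\end{notation}

\section{Cartier complexes and predisplays}\label{sec:equivalence}

In this section $A$ is any Cartier ring. We compute the Nygaard complexes of a free Cartier complex in \S\ref{sub:free}. We study completeness in \S\ref{sub:complete}, and prove Theorem \ref{thm:A} in \S\ref{sub:proof}.

\subsection{The free Cartier complex}\label{sub:free}

\begin{example}
The free Cartier complex $\cR e$ on a generator $e$ of degree $j$ has two nonzero terms, in degrees $j$ and $j+1$:
\[ \bigoplus_{n\ge1}V^n(Ae)\oplus\bigoplus_{n\ge0}AF^ne\ \xra{\ d\ }\ \bigoplus_{n\ge1}dV^n(Ae)\oplus\bigoplus_{n\ge0}AF^nde. \]
Each summand is a copy of $A$. For $n\ge0$, the operations not evident from the notation and the semilinearity of $F$ are
\begin{align*}
b\,V^n(ae)&=V^n(F^n(b)ae), & b\,dV^n(ae)&=dV^n(F^n(b)ae),\\
FV^{n+1}(ae)&=\tx\,V^n(ae), & FdV^{n+1}(ae)&=dV^n(ae),\\
V(aF^{n+1}e)&=V(a)F^ne, & V(aF^{n+1}de)&=V(a)F^nde,\\
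d(aF^ne)&=a\tx_nF^nde, & VdV^n(ae)&=V(1)\,dV^{n+1}(ae).
\end{align*}
Substitution shows that these satisfy the axioms. They are also consequences of the axioms, which proves freeness.

We grade $\cR e$ by \emph{level}: $e$, $d$, and the elements of $A$ have level $0$, while $F$ has level $1$ and $V$ has level $-1$. In $\cN(\cR e)$, we give $mt^a$ the level of $m$, and $\ang m_a$ the level of $m$ minus one. Then $\partial$ and the $\cS$-action preserve the level, and $\varphi$ raises it by one.
\end{example}

\begin{lemma}\label{lem:free}
The level $n$ part of $\cN(\cR e)$ is acyclic for $n<0$. For $n\ge0$ it is the complex of free $\cS$-modules of rank one
\[ \cS\cdot F^ne\xra{\ \tx_nt\ }\cS\cdot F^nde. \]
\end{lemma}
\begin{proof}
We may assume $e$ has degree $0$. Let $n<0$. In weights $\le0$, the differential is $d$ on level $n$ of $\cR e$. In weight $1$ it is $dV$ on level $n+1$, and in weights $\ge2$ it is $d$ on level $n+1$. Each of these is the identity map of $A$. For $n\ge0$, the identity $\ang b_aF^ne=\ang{bF^{n+1}e}_a$ shows that $F^ne$ is a basis, and likewise for $F^nde$.
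\end{proof}

\subsection{Iterated Nygaard filtrations}\label{sub:complete}

Both $\cN^iM$ and $\cN^0M$ contain $M^{\ge i}$, with quotient $M^{<i}$. The maps $\varphi,t^i\colon\cN^iM\to\cN^0M$ preserve these subcomplexes. The map $\varphi$ is the identity on the quotient. The map $t^i$ is the identity on the subcomplex, and on the quotient it is
\[ V_i\colon M^{<i}\to M^{<i},\qquad V_i(m)=V(\tx^{i-1-j}m)\quad\text{for }m\in M^j. \]

\begin{definition}\label{def:complete}
An object $M\in D(\Cart(A))$ is \emph{$V$-complete} if $M^{<i}$ is $V_i$-complete for every $i$.
\end{definition}

When $\tx=p$, this is equivalent to each $M^j$ being $V$-complete. This follows by induction on $i$, since a $V$-complete complex is also $p^aV$-complete.

\begin{proposition}\label{prop:iterated}
Form iterated fibre products using $\varphi$ on the left and $t^i$ on the right. For every $M$ and $i\ge0$ there is a fibre sequence
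\[ M^{\ge i}\to\lim\big(\cN^iM\times_{\cN^0M}\dotsb\times_{\cN^0M}\cN^iM\big)\to\lim(M^{<i},V_i). \]
So $M$ is $V$-complete if and only if the first map is an equivalence for all $i$.
\end{proposition}
\begin{proof}
The middle term is the fibre of
\[ \theta\colon\prod_{n\ge0}\cN^iM\to\prod_{n\ge0}\cN^0M,\qquad(c_n)\mapsto(\varphi c_n-t^ic_{n+1}). \]
On the subcomplex $\prod M^{\ge i}$, the map $\theta$ is surjective, and $c_0$ identifies its kernel with $M^{\ge i}$. On the quotient it is $(c_n)\mapsto(c_n-V_ic_{n+1})$.
\end{proof}

Call $M$ \emph{null} if $\cN M/t=0$.

\begin{lemma}\label{lem:completion}
\begin{enumerate}
\item The functor $M\mapsto\cN M/t$ preserves colimits.
\item Every $M$ has a map to a $V$-complete object $M^\wedge$, with null fibre.
\item If $Z$ is null and $M$ is $V$-complete, then $\RHom(Z,M)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $t\colon\cN^{i+1}M\to\cN^iM$ is the identity on $M^{\ge i+1}$, so its cone involves only finitely many columns.

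(2) Let $e_j$ denote a generator of degree $j$. The functor $M\mapsto M^{<i}$ is corepresented by the finite complex of projectives
\[ G^{<i}=(\cR e_{i-1}\to\dotsb\to\cR e_0),\qquad e_{j+1}\mapsto\pm de_j. \]
The operator $V_i$ comes from the endomorphism $e_j\mapsto V(\tx^{i-1-j}e_j)$. Let $C_i$ be the sequential colimit along this endomorphism. Then $M$ is $V$-complete if and only if $\RHom(C_i,M)=0$ for all $i$. Bousfield localization gives a map $M\to M^\wedge$ whose fibre is built from the $C_i$ by colimits and shifts.

By (1), it remains to see that $C_i$ is null. The endomorphism lowers the level by one, and the negative levels of $\cN G^{<i}$ are acyclic by Lemma \ref{lem:free}. So it acts locally nilpotently on the cohomology of $\cN G^{<i}/t$, as required.

(3) The object $Z^\wedge$ is null and $V$-complete. Since it is null, each $t^i$ is an equivalence, and hence so is each $V_i$. Completeness now forces $(Z^\wedge)^{<i}=0$ for all $i$. Thus $Z^\wedge=0$, and $\RHom(Z,M)=\RHom(Z^\wedge,M)=0$.
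\end{proof}

\subsection{The equivalence}\label{sub:proof}

\begin{proposition}\label{prop:unit}
The functor $\cN$ has a left adjoint $L$. For every predisplay $P$, the unit $P\to\cN LP$ is an equivalence modulo $t$.
\end{proposition}
\begin{proof}
For $r\ge0$, let $\Phi_r$ be the predisplay which is free over $\cS$ on an element $z$ of weight $r$ and its iterates $\varphi z,\varphi^2z,\dotsc$ of weight $0$. By \eqref{eq:hom} we have $\RHom(\Phi_r,P)=P_r$, so the $\Phi_r$ generate $\Pre(A)$.

The functor $\cN^r$ is corepresented by the complex of projectives
\[ G_r=(\dotsb\xra\delta\cR e_2\xra\delta\cR e_1\xra\delta\cR e_0),\qquad
\delta e_{j+1}=\begin{cases}\pm dVe_j&j+1=r,\\ \pm de_j&\text{otherwise.}\end{cases} \]
Hence $L$ exists, and $L\Phi_r=G_r$. The unit sends $z$ to the universal cycle, whose $j$th component is $\ang{e_j}_{r-j}$ for $j<r$ and $e_jt^{j-r}$ for $j\ge r$. By Lemma \ref{lem:completion}(1), it suffices to treat $P=\Phi_r$.

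Shift the levels so that $e_j$ has level $\epsilon_j$, where $\epsilon_j=1$ for $j<r$ and $\epsilon_j=0$ for $j\ge r$. Then $\delta$ preserves levels, and $\varphi^nz$ has level $n$. Let $N(n)\subset\cN G_r$ be the product over $j$ of the level $n$ parts of $\cN(\cR e_j)$. The inclusion $\bigoplus_nN(n)\to\cN G_r$ is an equivalence modulo $t$. Indeed, the two sides have the same subcomplex $j\le i$, and on both quotients $t$ is bijective from weight $i+1$ to weight $i$.

We compute $N(n)$ with Lemma \ref{lem:free}. The columns with $n<\epsilon_j$ are acyclic. For $n<0$ this means all of the columns, and $N(n)/t=0$ by the same reduction to finitely many $j$. For $n\ge0$ they form a subcomplex with finitely many columns, which we divide out. Let $j_0$ be the first remaining index, so that $j_0=r$ for $n=0$ and $j_0=0$ for $n\ge1$. What remains is a complex in total degrees $0$ and $1$,
\[ \prod_{j\ge j_0}\cS x_j\longrightarrow\prod_{j\ge j_0}\cS y_j,\qquad x_j=F^{n-\epsilon_j}e_j,\quad y_j=F^{n-\epsilon_j}de_j. \]
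Here $\partial x_j$ is a multiple of $y_j$, and $\delta x_{j+1}=\pm y_j$. For $j+1=r$, the last identity is $F^ndV=F^{n-1}d$. So the differential is triangular and bijective on $\prod_{j>j_0}\cS x_j$, and the projection to $\cS x_{j_0}$ is a quasi-isomorphism.

This projection sends $\varphi^nz$ to $x_{j_0}$. Hence $\cS\cdot\varphi^nz\to N(n)$ is an equivalence for each $n\ge0$. Summing over $n$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:equivalence}
The functor $\cN$ is fully faithful on $V$-complete objects. Their essential image consists of the predisplays $P$ such that
\begin{equation}\label{eq:local}
\RHom(Z,P)=0\quad\text{for all $Z\in\Pre(A)$ with $Z/t=0$.}
\end{equation}
This holds whenever $P$ is $t$-complete and $P_0$ is $\tx$-complete. In particular, it holds for all perfect displays if $A$ is $\tx$-complete. If $\tx=p$, then $\cN$ is an equivalence from $(p,V)$-complete objects to $(p,t)$-complete predisplays.
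\end{theorem}
\begin{proof}
By Proposition \ref{prop:unit} and the triangle identity, the counit $L\cN M\to M$ has null cone. So for $V$-complete $M'$, Lemma \ref{lem:completion}(3) gives
\[ \RHom(M,M')=\RHom(L\cN M,M')=\RHom(\cN M,\cN M'). \]
If $Z/t=0$ then $LZ$ is null, so $\cN M'$ satisfies \eqref{eq:local}. Conversely, let $P$ satisfy \eqref{eq:local}, and let $Z$ be the cone of $P\to\cN((LP)^\wedge)$. Then $Z/t=0$, and $Z$ itself satisfies \eqref{eq:local}. Hence $Z=0$.

If $Z/t=0$, then $t$ is invertible on $Z$ and $\tx=\sigma(t)$ is invertible on $\sigma^*Z$. So both terms of \eqref{eq:hom} vanish when $P$ is $t$-complete and $P_0$ is $\tx$-complete. If $A$ is $\tx$-complete, then $\cS$ is $t$-complete. A perfect display $P$ then has both properties, since $P_0=P[1/t]_0$ is perfect over $A$.

Finally let $\tx=p$. Since $\cN$ preserves limits and is conservative on $V$-complete objects, such an $M$ is $p$-complete if and only if $\cN M$ is. In that case $\cN M$ is also $t$-complete. To see this, note that $\lim_iM^{\ge i}=0$, and that $t$ acts on the quotients $M^{<i}$ as $p$ times the projection. The limit of the quotients is therefore $p$-complete and zero modulo $p$.
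\end{proof}

\begin{example}
Let $R$ be perfectoid, let $A=\Ainf(R)$, and let $S$ be a quasiregular semiperfectoid $R$-algebra. By \cite[\S6.1]{BMS2} we can identify $\TC^-_{2*}(R;\Z_p)$ with $\cS$, in such a way that the cyclotomic Frobenius sends $u$ to $t^{-1}$ and $t$ to $\tx t$. Multiplying the Frobenius by $t^i$ in weight $i$ makes $P=\TC^-_{2*}(S;\Z_p)$ a predisplay. It is $t$-complete, and $P_0$ is $\tx$-complete \cite[\S7]{BMS2}. So $P=\cN M$ for a unique $V$-complete $M$.

The spectrum $\TR^{h\mathbf T}$ is the fibre of a map $\prod\TC^-\to\prod\TP$ of even spectra, which induces the map $\theta$ of Proposition \ref{prop:iterated}. Therefore
\[ \pi_{2i}\TR(S;\Z_p)^{h\mathbf T}=H^0(M^{\ge i}),\qquad\pi_{2i-1}\TR(S;\Z_p)^{h\mathbf T}=H^1(M^{\ge i}). \]
Thus in integer degrees, the limit in Example \ref{ex:intro-tr} is the brutal filtration of $M$. The odd groups may be nonzero, but $M$ with its operators still determines $\TC^-_*(S;\Z_p)$.
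\end{example}

\section{Nygaard complexes of smooth schemes}\label{sec:geometry}

In this section we prove Theorem \ref{thm:B}. We find a flat model for the Nygaard complexes of a small affine scheme in \S\ref{sub:local}. We prove a Nakayama lemma in \S\ref{sub:nakayama}, and use it in \S\ref{sub:finite} and \S\ref{sub:duality} to reduce everything to Hodge cohomology. The analogous reduction for $F$-gauges over a perfect field is in \cite{Bha22}.

\subsection{A local model}\label{sub:local}

Let $p$ be nilpotent in $R$, and let $B=R[x_1^{\pm1},\dotsc,x_d^{\pm1}]$. Every smooth $R$-scheme of relative dimension $d$ is Zariski-locally \'etale over $B$. We recall two facts.

First, let $S$ be \'etale over $B$. Then $\W_n(S)$ is the \'etale $\W_n(B)$-algebra lifting $S$, and
\begin{equation}\label{eq:etale}
\W_n\Omega^j_{S/R}=\W_n(S)\otimes_{\W_n(B)}\W_n\Omega^j_{B/R}
\end{equation}
by \cite[Propositions 1.7 and A.8]{LZ04}.

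Second, $\W_n\Omega^*_{B/R}$ is graded by \emph{multidegrees} $k\in\Z[1/p]^d$; see \cite[\S2]{LZ04} and \cite[\S10.4]{BMS1}. Products and $d$ respect this grading, $F$ multiplies it by $p$, and $V$ divides it by $p$. The group $\mathrm{GL}_d(\Z)$ permutes the summands, so it is enough to describe $k=(k_1,0,\dotsc,0)$. That summand is
\[ (E^0_{k_1}\oplus E^1_{k_1})\otimes\textstyle\bigwedge(\dlog[x_2],\dotsc,\dlog[x_d]). \]
Let $s\ge0$ be minimal with $p^sk_1\in\Z$. Then $E^0_{k_1}$ and $E^1_{k_1}$ are copies of $\W_{n-s}(R)$, and are zero if $s\ge n$. The element $a\in\W_{n-s}(R)$ corresponds to
\[ V^s(a[x_1]^{p^sk_1})\in E^0_{k_1},\qquad\qquad
\left.\begin{cases}dV^s(a[x_1]^{p^sk_1})&s>0\\ a[x_1]^{k_1}\dlog[x_1]&s=0\end{cases}\right\}\in E^1_{k_1}. \]
In particular $\W_n\Omega^j_{S/R}=0$ for $j>d$.

\begin{example}\label{ex:Gm}
We work out $\cN^{(n)}_{B/R}$ for $d=1$. If $m$ has multidegree $k$, give $mt^a$ multidegree $k$ and $\ang m_a$ multidegree $k/p$. The part of multidegree $k$ is then
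\[ E^0_k\xra dE^1_k\quad(\text{weights}\le0),\qquad E^0_{pk}\xra{dV}E^1_k\quad(\text{weight }1),\qquad E^0_{pk}\xra dE^1_{pk}\quad(\text{weights}\ge2). \]
Here $E_k$ is taken in $\W_{n+1}\Omega$, and $E_{pk}$ in $\W_n\Omega$.

If $k\notin\Z$, all of these groups are copies of $\W_{n+1-s}(R)$. The maps are identities, except that for $s=1$ the last one is multiplication by the unit $pk$. So this part is acyclic. If $k\in\Z$, this part is the complex of free modules
\[ \cS^{(n)}\cdot[x]^k\xra{\ kt\ }\cS^{(n)}\cdot[x]^k\dlog[x]. \]
\end{example}

Now let $S$ be \'etale over $B$. Put $\tilde B=\W_{n+1}(R)[x_1^{\pm1},\dotsc,x_d^{\pm1}]$, and let $\tilde S$ be the \'etale $\tilde B$-algebra lifting $S$. The maps $\tilde B\to B$ and $\W_{n+1}(B)\to B$ have nilpotent kernels. So the map $\tilde B\to\W_{n+1}(B)$ given by $x_i\mapsto[x_i]$ yields a unique isomorphism
\[ \tilde S\otimes_{\tilde B}\W_{n+1}(B)=\W_{n+1}(S) \]
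lifting the identity of $S$. This induces a map of dg $\cS^{(n)}(R)$-algebras
\[ \kappa_S\colon\Big(\bigoplus_j\cS^{(n)}(R)(-j)\otimes_{\W_{n+1}(R)}\Omega^j_{\tilde S/\W_{n+1}(R)},\ t\cdot d\Big)\longrightarrow\cN^{(n)}_{S/R}. \]

\begin{proposition}\label{prop:local}
The map $\kappa_S$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We adapt the proof of \cite[Theorem 3.5]{LZ04}, which treats weight $0$; compare \cite{Lan18}.

First let $S=B$. The map respects multidegrees and the action of $\mathrm{GL}_d(\Z)$. In multidegree $(k_1,0,\dotsc,0)$, the target is the complex of Example \ref{ex:Gm} tensored with the exterior algebra on the cycles $\dlog[x_2],\dotsc,\dlog[x_d]$. So $\kappa_B$ is an isomorphism onto the integral multidegrees, and the complement is acyclic.

For general $S$, we have $\W_{n+1}(S)\otimes_{\W_{n+1}(B),F}\W_n(B)=\W_n(S)$. Indeed, both sides are \'etale over $\W_n(B)$, and modulo a nilpotent ideal the natural map is the relative Frobenius of $B/p\to S/p$. Together with \eqref{eq:etale}, this shows that termwise $\kappa_S=\tilde S\otimes_{\tilde B}\kappa_B$.

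Choose $N$ with $p^N=0$ in $\W_{n+1}(R)$, and let $B'\subset\tilde B$ be the $\W_{n+1}(R)$-subalgebra generated by the $x_i^{\pm p^N}$. This inclusion is a universal homeomorphism, so $\tilde S=S'\otimes_{B'}\tilde B$ for an \'etale $B'$-algebra $S'$. The derivation $d$ vanishes on $B'$, hence on $S'$. Therefore both differentials are $S'$-linear, and $\kappa_S=S'\otimes_{B'}\kappa_B$ as a map of complexes. We conclude by flatness.
\end{proof}

\begin{corollary}\label{cor:basechange}
Let $R\to R'$ be a map of rings in which $p$ is nilpotent, and let $n'\le n$. Let $X$ be smooth, separated, and quasi-compact over $R$. Then
\[ \RG(X,\cN^{(n)}_{X/R})\otimes_{\cS^{(n)}(R)}\cS^{(n')}(R')\xra{\ \sim\ }\RG(X_{R'},\cN^{(n')}_{X_{R'}/R'}). \]
\end{corollary}
\begin{proof}
The map is defined without choices. The terms of $\cN^{(n)}$ are quasi-coherent on $\W_{n+1}(X)$, so a finite affine cover reduces us to $X=\Spec S$ with $S$ \'etale over $B$. The source of $\kappa_S$ is a bounded complex of flat $\cS^{(n)}(R)$-modules. Its formation commutes with the base change, compatibly with $\kappa_S$.
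\end{proof}

\subsection{A Nakayama lemma}\label{sub:nakayama}

From now on $R$ is $p$-adically complete and $\cS=\cS(R)$. Put $R_n=R/p^{n+1}$ and $\cS^{[n]}=\cS^{(n)}(R_n)$, so that $\cS=\lim\cS^{[n]}$ weightwise. In particular $\W(R)$ is $p$-complete.

Let $\fm$ be the kernel of $\cS^{[n]}\to R/p$. Its weight $0$ part $\fm_0$ is generated by $p$ and the image of $V$. It is nilpotent, because $V(a)V(b)=pV(ab)$. Hence finite projective modules lift from $R/p$ to $\W(R)$, uniquely up to isomorphism.

The ideal $\fm$ itself is not nilpotent, since it contains $t$, so we need to restrict the modules. Say that a graded module or complex has \emph{finite width} if $t$ acts invertibly in all sufficiently low weights and $u$ acts invertibly in all sufficiently high weights. Perfect complexes have finite width. A module of finite width is generated in a finite interval of weights.

\begin{lemma}\label{lem:nakayama}
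Let $K^{[n]}$ be bounded above complexes of graded $\cS^{[n]}$-modules of finite width, with equivalences $K^{[n+1]}\otimes\cS^{[n]}\simeq K^{[n]}$. Suppose that $\bar K=K^{[0]}\otimes R/p$ is represented by a bounded complex $\bar Q$ of finite projective graded $R/p$-modules. Then $K=\lim K^{[n]}$ is represented by a complex $Q$ with terms
\[ Q^m=\bigoplus_j\cS(-j)\otimes_{\W(R)}L^m_j, \]
where $L^m_j$ is a finite projective lift of $\bar Q^m_j$. Moreover $K\otimes\cS^{[n]}\simeq K^{[n]}$.
\end{lemma}
\begin{proof}
Let $H$ be a graded $\cS^{[n]}$-module generated in a finite interval $J$ of weights, with $\fm H=H$. We claim that $H=0$. A homogeneous element with weight in $J$ is a sum of terms $ah$, where $a\in\fm$ and $h$ are homogeneous and $h$ has weight in $J$. Iterate this $N|J|$ times. In each resulting term, some weight is visited $N+1$ times, so the coefficient has $N$ factors in $\fm_0$. For large $N$ it vanishes, which proves the claim.

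Applying the claim to the top cohomology shows that $\bar K\in D^{\le b}$ implies $K^{[n]}\in D^{\le b}$ for all $n$. This settles the case $\bar Q=0$.

We induct on the number of nonzero terms of $\bar Q$. Let $b$ be its top degree. Since all $K^{[n]}$ lie in $D^{\le b}$, the maps $H^b(K^{[n+1]})\to H^b(K^{[n]})\to H^b(\bar K)$ are surjective. By the Milnor sequence, so is $H^b(K)\to H^b(\bar K)$. Hence $\bar Q^b[-b]\to\bar K$ lifts to a map $Q^b[-b]\to K$. Let $K'$ be its cone.

The cones of $Q^b[-b]\otimes\cS^{[n]}\to K^{[n]}$ form a system of the same kind, with limit $K'$. Its reduction is $\bar Q$ with the top term removed. By induction $K'$ is represented by a complex of the required form in degrees $<b$, and commutes with base change. Both assertions follow for $K=\fib(K'\to Q^b[1-b])$.
\end{proof}

\begin{corollary}\label{cor:nakayama}
A map of perfect complexes of graded $\cS$-modules is an equivalence if it becomes one over $R/p$.
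\end{corollary}
\begin{proof}
Its cone $K$ is the limit of the $K\otimes\cS^{[n]}$. Apply Lemma \ref{lem:nakayama} with $\bar Q=0$.
\end{proof}

\subsection{Finiteness, base change, and the K\"unneth formula}\label{sub:finite}

Let $X$ be smooth and proper over $R$, and put $X_n=X\otimes R_n$. As in \cite{Sul26}, we use the continuous de Rham-Witt complexes
\[ \W_m\Omega_{X/R}=\lim_n\W_m\Omega_{X_n/R_n},\qquad\W\Omega_{X/R}=\lim_m\W_m\Omega_{X/R}. \]
The transition maps are surjective on affine opens. So the \v Cech complex of $\W\Omega_{X/R}$ on a finite affine cover represents $M_X$ as a complex of Cartier complexes.

\begin{proof}[Proof of Theorem \ref{thm:B}, except (4)]
Each $M_X^j$ is a limit of complexes on which $V$ is nilpotent, so $M_X$ is $V$-complete.

We have $\cP(X/R)=\lim K^{[n]}$, where $K^{[n]}=\RG(X_n,\cN^{(n)}_{X_n/R_n})$. These complexes are bounded. They have finite width, because $t$ is invertible in weights $\le0$ and $u$ is invertible in weights $>d$. They are compatible with base change by Corollary \ref{cor:basechange}. Since $K^{[0]}$ is Hodge-filtered de Rham cohomology,
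\begin{equation}\label{eq:hodge}
\bar K=\bigoplus_j\RG(X_0,\Omega^j_{X_0/R_0})(-j)[-j],
\end{equation}
which is perfect over $R/p$. By Lemma \ref{lem:nakayama}, $\cP(X/R)$ is perfect over $\cS$, with reduction \eqref{eq:hodge}.

For $i>d$, the map $\varphi\colon\cN^i\W\Omega\to\W\Omega$ is the identity of the de Rham-Witt complex. By \eqref{eq:sigma}, $\cP(X/R)$ is therefore a perfect display.

Lemma \ref{lem:nakayama} and Corollary \ref{cor:basechange} identify the base change of $\cP(X/R)$ to each $\cS^{(m)}(R_n)$. Tensoring with a perfect complex commutes with the limit over $n$, so
\begin{equation}\label{eq:truncated}
\cP(X/R)\otimes\cS^{(m)}(R)\simeq\RG(X,\cN^{(m)}_{X/R}).
\end{equation}
The case $m=0$ is (1). The map in (2) comes from functoriality, and the map in (3) from the product of Lemma \ref{lem:leibniz}. Both are maps of perfect displays. Over $R/p$ they become the base change and K\"unneth equivalences for Hodge cohomology, so Corollary \ref{cor:nakayama} applies.
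\end{proof}

The display also controls every finite level, by an algebraic version of the isotropy separation squares used in \cite{Sul26}.

\begin{corollary}
Put $P^{(m)}=\cP(X/R)\otimes\cS^{(m)}(R)$. With fibre products formed along $\varphi$ and $t^i$,
\[ \RG(X,\W_{n+1}\Omega^{\ge i}_{X/R})\simeq P^{(n)}_i\times_{P^{(n-1)}_0}P^{(n-1)}_i\times_{P^{(n-2)}_0}\dotsb\times_{P^{(0)}_0}P^{(0)}_i. \]
\end{corollary}
\begin{proof}
The map $\varphi\colon\cN^{(n)}_i\to\W_n\Omega^\bullet$ sends $\W_{n+1}\Omega^{\ge i}$ into $\W_n\Omega^{\ge i}$, and is the identity on the quotients. So $\W_{n+1}\Omega^{\ge i}\simeq\cN^{(n)}_i\times_{\W_n\Omega^\bullet}\W_n\Omega^{\ge i}$. Now induct, using \eqref{eq:truncated}.
\end{proof}

\subsection{Duality}\label{sub:duality}

Let $Y=X\times X$, and let $Z\subset Y$ be the diagonal. We define its class by the formula that Gros \cite{Gro85} uses over a perfect field.

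\begin{lemma}\label{lem:class}
Suppose that $p$ is nilpotent in $R$.
\begin{enumerate}
\item We have $\mathcal H^q_Z(\W_n\Omega^j_{Y/R})=0$ for $q<d$.
\item Let $f_1,\dotsc,f_d$ be local generators of the ideal of $Z$. The \v Cech class of $\dlog[f_1]\dotsm\dlog[f_d]$ in $\mathcal H^d_Z(\W_n\Omega^d_{Y/R})$ does not depend on the generators.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Near a point of $Z$, the scheme $Y$ is \'etale over a torus with coordinates $x_1,\dotsc,x_{2d}$, and $Z$ is given by $x_1=\dotsb=x_d=1$. On the torus, the $[x_i]$ are homogeneous units for the multigrading. So there $\W_n\Omega^j$ has the form $E\otimes_\Z\Z[x_1^{\pm1},\dotsc,x_{2d}^{\pm1}]$ for an abelian group $E$. Its local cohomology along $[x_1]-1,\dotsc,[x_d]-1$ is thus concentrated in degree $d$. The same holds on $Y$ by the flat base change \eqref{eq:etale}.

(2) We work in the local ring at a point of $Z$. Two choices differ by a product of diagonal and elementary matrices, and the class is invariant under permutations. Every element of a local ring is a unit or a sum of two units. So it suffices to replace $f_1$ by $vf_1$ for a unit $v$, or by $f_0=f_1+f_2$.

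In the first case the cocycle changes by $\dlog[v]\dlog[f_2]\dotsm\dlog[f_d]$. This is defined without inverting $f_1$, so it is a coboundary.

In the second case, cover the complement of $Z$ by $D(f_0),\dotsc,D(f_d)$. Consider the alternating cochain $(i_1,\dotsc,i_d)\mapsto\dlog[f_{i_1}]\dotsm\dlog[f_{i_d}]$. Its coboundary is $\prod_{i=1}^d\dlog[f_i/f_0]$. This contains the factor $\dlog[a]\dlog[1-a]$ with $a=f_1/f_0$. That factor is pulled back from a smooth curve over $R$, where $\W_n\Omega^2=0$. So the cochain is a cocycle. Its restrictions to the subcovers omitting $f_0$ and $f_1$ are the two cocycles being compared.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(4)]
By Lemma \ref{lem:class}(1), the complex $\RG_Z(Y_n,\W_n\Omega^{\ge d})$ lies in $D^{\ge2d}$. Its $H^{2d}$ consists of the closed global sections of $\mathcal H^d_Z(\W_n\Omega^d)$. The classes of Lemma \ref{lem:class}(2) are closed, and compatible with $F$ and with varying $n$. They therefore define a $\varphi$-fixed element of $H^{2d}_Z(Y,\W\Omega^{\ge d})$.

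Since lower cohomology vanishes, this element lifts uniquely to the fibre of $\varphi-1$. Forgetting supports, we get a class of degree $2d$ in
\[ \fib\big(\varphi-t^d\colon\cP(Y/R)_d\to\cP(Y/R)_0\big)=\RHom(\cS(-d),\cP(Y/R)). \]
By the K\"unneth formula, this is a map $\cS(-d)[-2d]\to\cP(X/R)^{\otimes2}$.

By Corollary \ref{cor:nakayama}, we may test the induced map $\cP(X/R)^\vee(-d)[-2d]\to\cP(X/R)$ over $R/p$, and then on geometric fibres. There our class is, up to sign, the class of the diagonal in Hodge cohomology. That class acts as the identity correspondence \cite[\S3]{CR11}, so it is nondegenerate.
\end{proof}

\section{Special cases}\label{sec:applications}

In this section we impose hypotheses on the smooth proper family $X/R$, and write $\cP=\cP(X/R)$. We prove the Langer-Zink conjecture in \S\ref{sub:lz}, describe Witt vector cohomology in \S\ref{sub:witt}, and treat ordinary families in \S\ref{sub:ordinary}.

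\subsection{Projective cohomology}\label{sub:lz}

We will use the following observation, in which ranks are functions on $\Spec R/p$. Consider a bounded complex of finite projective modules over $\W(R)$ or $\W_n(R)$. Suppose that its cohomology is projective, and has in each degree the same rank as the corresponding term. Then its differential is zero. Indeed, the complex is the sum of its cohomology and a contractible complex, whose terms have rank zero.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume (i). Then \eqref{eq:hodge} is represented by the modules $H^q(X,\Omega^j)/p$ with zero differential. By Lemma \ref{lem:nakayama}, $\cP$ is represented by a complex $Q$ with
\[ Q^m=\bigoplus_j\cS(-j)\otimes L^m_j,\qquad L^m_j\otimes R/p\cong H^{m-j}(X,\Omega^j)/p. \]
We claim that its differential $\partial$ vanishes.

By \eqref{eq:truncated}, the complex $Q_0\otimes\W_n(R)$ computes $H^*_{\mathrm{crys}}(X/\W_n(R))$. These modules are projective, so they have the same ranks as de Rham cohomology. By degeneration, those are the ranks of the terms $Q^m_0=\bigoplus_jL^m_j$. The observation shows that $\partial$ vanishes on $Q_0\otimes\W_n(R)$ for all $n$, and hence on $Q_0$.

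The complex $\sigma^*Q$ has terms $\bigoplus_jF^*L^m_j$, which have the same ranks. It is equivalent to $Q_0$ via $\varphi$. So $\sigma^*\partial=0$ as well.

Now a component of $\partial$ is a linear map $L^m_j\to\cS_{j-j'}\otimes L^{m+1}_{j'}$. If $j\le j'$, then $\cS_{j-j'}=\W(R)t^{j'-j}$, and the component is detected on $Q_0$. If $j>j'$, then $\sigma\colon\cS_{j-j'}\to\W(R)$ is bijective, and the component is detected on $\sigma^*Q$. This proves the claim. Thus $H^m(\cP)=Q^m$, and $\varphi$ induces an isomorphism $\sigma^*Q^m\to Q^m_0$. This is (ii).

Conversely, assume (ii). As a complex of graded modules, $\cP$ is the sum of its projective cohomology groups. Base change to $R[t]$ and to $\cS^{(n)}(R)$ gives (i), by \eqref{eq:truncated}.

Finally, in the setting of Motivation \ref{mot:lz}, the module $H^m_{\mathrm{crys}}(X/\W_n(R))$ is the de Rham cohomology of the lift over $\W_n(R)$. So the hypotheses of the conjecture imply (i).
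\end{proof}

\begin{remark}\label{rmk:false}
Let $\tilde X$ be the given lift of $X$ over $\W_n(R)$, and let $I=V\W_{n-1}(R)$. Conjecture 4.1 of \cite{LZ07} (see \cite[Theorem 2.1]{GL21}) predicts that $\cN^{(n-1)}_i$ is isomorphic in the derived category to
\[ I\otimes\cO_{\tilde X}\xra{pd}\dotsb\xra{pd}I\otimes\Omega^{i-1}_{\tilde X}\xra d\Omega^i_{\tilde X}\xra d\dotsb. \]
Take $R$ a perfect field, $n=2$, and $i>d$. The first complex is then the de Rham complex of $X$, and the second is $\bigoplus_j\Omega^j_X[-j]$. So the conjecture would force Hodge-de Rham degeneration for every smooth projective variety which lifts to the Witt vectors. Petrov \cite{Pet23} has constructed such a variety for which degeneration fails.
\end{remark}

\subsection{Witt vector cohomology}\label{sub:witt}

For any effective complex $P$ we have
\begin{equation}\label{eq:weightzero}
(P/t)_0\simeq(P\otimes_\cS R)_0,
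\end{equation}
as one checks on the generators $\cS(-r)$. If $P=\cN M$, the left side is $M^0/V$, which is thereby a complex of $R$-modules.

\begin{corollary}
Assume the conditions of Theorem \ref{thm:C}, and let $P$ be the display $H^m(\cP)$. Then $H^m(X,\W\cO_X)$ is the universal $V$-complete Cartier module $E$ equipped with a $\W(R)$-linear map $f\colon P_0\to E$ such that
\[ f\varphi=Ff\ \text{ on }P_0,\qquad ft=Vf\varphi\ \text{ on }P_1. \]
\end{corollary}
\begin{proof}
By Theorem \ref{thm:equivalence}, $P=\cN M$ for a $V$-complete $M$. By \eqref{eq:weightzero}, $M^0/V$ is concentrated in degree $0$. By completeness, so is $M^0$.

The functor $\sigma^*$ commutes with the truncations of $\cP$, because $\cP$ is a sum of shifts of projective modules. So the predisplay $\cP$ is an iterated extension of the $H^m(\cP)[-m]$. It follows that $H^m(X,\W\cO_X)=M^0$.

Regard $E$ as a Cartier complex in degree $0$. Then $\Hom(M^0,E)=\Hom(M,E)=\Hom(P,\cS(E))$. A map of predisplays $P\to\cS(E)$ which is $f$ in weight $0$ must be $\ang{f\varphi}_i$ in weight $i\ge1$. This formula defines a map of predisplays exactly when the two identities hold.
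\end{proof}

When the Artin-Mazur functor of $X$ in degree $m$ is a smooth formal group, this describes its Cartier module \cite[II.4]{AM77}. For displays of weights $0$ and $1$, the presentation is Zink's \cite{Zin02}.

\subsection{Ordinary families}\label{sub:ordinary}

Recall that a smooth proper variety over a perfect field is ordinary if and only if $F$ is bijective on all $H^q(\W\Omega^j)$ \cite[IV.4.13]{IR83}. This condition is insensitive to extension of the perfect field.

\begin{lemma}\label{lem:unitroot}
Let $E$ be a $V$-complete complex of Cartier modules over $\W(R)$, with $E/V$ perfect over $R$. Suppose that for each map from $R$ to a perfect field $k$ of characteristic $p$, there is a map $E\to E_k$ to a complex of Cartier modules over $\W(k)$, such that $F$ is an equivalence on $E_k$ and $(E/V)\otimes_Rk\simeq E_k/V$. Then $E$ is perfect over $\W(R)$, and $\cS\otimes_{\W(R)}E\to\cS(E)$ is an equivalence.
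\end{lemma}
\begin{proof}
Let $g\colon U\to E$ be a linear map from a bounded complex of finite projective $\W(R)$-modules. Let $g_n\colon F^{n*}U\to E$ be the linearization of $F^ng$, and let $\bar g_n\colon F^{n*}U\otimes R\to E/V$ be its reduction. The $\cS$-linear extension of $g_n$ is $g_n$ in weight $0$ and $g_{n+1}$ in weight $1$. So \eqref{eq:weightzero} gives fibre sequences
\[ \cone(g_{n+1})\xra V\cone(g_n)\to\cone(\bar g_n). \]
Since $\W(R)$ and $E$ are $V$-complete, $\lim_n\cone(g_n)=0$.

Suppose that $\cone(\bar g_0)\in D^{\le b}$. Over $k$, the operator $F$ is invertible and commutes with $V$. Hence $\cone(\bar g_n)\otimes k$ is a Frobenius twist of $\cone(\bar g_0)\otimes k$. The complexes $\cone(\bar g_n)$ are perfect over $R$, and $p$ lies in every maximal ideal, so they all lie in $D^{\le b}$. Then $\cone(g_1)$ is the limit of a tower in $D^{\le b}$ which is surjective on $H^b$, so it lies in $D^{\le b}$ too. Thus $H^b(\cone g_0)\to H^b(\cone\bar g_0)$ is surjective.

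Start from $U=0$, and represent $\cone(\bar g_0)$ by a bounded complex of finite projective $R$-modules. As in Lemma \ref{lem:nakayama}, the surjectivity lets us lift its top term and enlarge $U$ so as to remove that term. After finitely many steps $\cone(\bar g_0)=0$. Then all $\cone(\bar g_n)$ vanish, so $g_0$ and $g_1$ are equivalences. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Put $\cP^{\ge j}=\cN(M_X^{\ge j})$. There are fibre sequences of predisplays
\begin{equation}\label{eq:slope}
\cP^{\ge j+1}\to\cP^{\ge j}\to\cS(M_X^j)(-j)[-j].
\end{equation}
We show by induction on $j$, for all ordinary families at once, that $\cP^{\ge j}$ is perfect and commutes with base change. For $j=0$ this is Theorem \ref{thm:B}.

By \eqref{eq:weightzero}, the weight $j$ part of $\cP^{\ge j}\otimes R$ is $(M_X^j/V)[-j]$. So $M_X^j/V$ is perfect and commutes with base change. Lemma \ref{lem:unitroot} applies, with $E_k=M^j_{X_k}$. It shows that $M_X^j$ is perfect and that $\cS\otimes M_X^j\simeq\cS(M_X^j)$. In particular, $F^*M_X^j\simeq M_X^j$ and $M_X^j\otimes R\simeq M_X^j/V$. The last equivalence and Corollary \ref{cor:nakayama} show that $M_X^j$ commutes with base change. By \eqref{eq:slope}, the induction continues.

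It remains to split \eqref{eq:slope}. Let $U=M_X^j$ and $U'=M_X^{j'}$ with $j<j'$. By \eqref{eq:hom}, the complex $\RHom(\cS(-j)\otimes U,\cS(-j')\otimes U')$ is the fibre of
\[ \RHom_{\W(R)}(U,U')\to\RHom_{\W(R)}(F^*U,U'),\qquad f\mapsto p^{j'-j}F\circ F^*f-f\circ F. \]
Both sides are $p$-complete, and $f\mapsto f\circ F$ is an equivalence. Hence the fibre vanishes. So each sequence \eqref{eq:slope} has a unique splitting. This gives the decomposition. In weight $0$ it splits the brutal filtration, so the slope spectral sequence degenerates.
\end{proof}

\end{document}
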